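# Electric-Magnetic Duality On The Singular Fibers Of The Hitchin Fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapustin and Witten obtain the geometric Langlands correspondence from a T-duality between the Hitchin fibrations of dual groups. Outside type A, this duality has been established only on smooth fibers. We prove it over the whole elliptic locus, orbifold points included, for simply-laced groups, and in particular for $D_n$, $E_6$, $E_7$ and $E_8$. The Poincaré bundle extends to a Cohen-Macaulay sheaf, which gives an equivalence of derived categories and carries zerobranes to magnetic eigenbranes. The main tool is the algebra of twisted differential operators on the moduli stack of bundles, reduced modulo a large prime.

**Contents**

1. Introduction
2. The Hitchin Fibration Over The Elliptic Locus
3. From Flatness To Duality
4. Differential Operators In Characteristic $p$
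5. Zerobranes And Magnetic Eigenbranes

## 1. Introduction

In the gauge theory approach to the geometric Langlands program [1], S-duality becomes T-duality along the fibers of the Hitchin fibration. A zerobrane for the group ${}^LG$ is an eigenbrane of the Wilson operators. Its dual, a brane wrapped on a Hitchin fiber for $G$, is therefore an eigenbrane of the 't Hooft operators. The description of this dual in [1] treats the fiber as a torus and keeps the zerobrane away from singular points of the moduli space. Our purpose is to remove both restrictions over the elliptic locus. We work in complex structure $I$, where the duality is a precise statement about coherent sheaves, called the classical limit of geometric Langlands duality in [2].

For smooth fibers, the duality is due to Hausel and Thaddeus in type A [3], and to Donagi and Pantev for all groups [2]. Chen and Zhu gave an algebraic proof [4]. For $GL_n$, Arinkin extended it over the elliptic locus, using Haiman's theorems on Hilbert schemes [5]. His construction has since been carried to reduced spectral curves [6], to $SL_n$ and $PGL_n$ [7], and to stacks of type A Higgs bundles beyond the elliptic locus [8]. All of this work rests on the spectral curve.

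For other groups much less is known. Arinkin and Fedorov obtained a fully faithful functor from line bundles on integral fibers [9], but line bundles do not account for the singular points of the dual fiber. The recent local duality of Dhillon, Fedorov and Pantev assumes a smooth cameral cover [10]. The de Rham correspondence is now a theorem [11], but we know of no way to deduce the classical limit from it.

Let $G$ be a simple, simply-connected, simply-laced complex group of rank at least two, with center $\mathcal Z$, so that ${}^LG=G/\mathcal Z$. Let $C$ be a smooth projective curve of genus $g\ge2$, and let $B$ be the elliptic locus in the Hitchin base. Let $X\to B$ be the stack of $G$ Higgs bundles, with $\mathcal Z$ removed from the automorphism groups. Let $Y\to B$ be the stack of topologically trivial ${}^LG$ Higgs bundles.

*Duality Theorem.* The Poincaré bundle of the smooth fibers extends to a maximal Cohen-Macaulay sheaf $\mathcal P$ on $X\times_BY$, flat over both factors. The functor
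$$\Phi:D^b(Y)\to D^b(X),\qquad \Phi(F)=R\mathrm{pr}_{1*}(\mathcal P\otimes^L\mathrm{pr}_2^*F),$$
is an equivalence. It intertwines the Wilson and 't Hooft operators at every point of $C$ where the Higgs field is regular semisimple.

The proof has three main ideas. The first, in section 2, is that the determinant line bundle $\Theta$ gives an explicit candidate for $\mathcal P$. The second, in section 3, is that flatness of this candidate and its dual implies everything else. The third, in section 4, is that flatness can be proved in characteristic $p$. There the differential operators on $K^{1/2}\otimes\Theta$, which form the algebra at $\Psi=1$ in section 11.3 of [1], become an Azumaya algebra. We identify its splitting bundle, up to duality and translation, with the transform of $\Theta^p$. That transform is therefore locally free on every fiber, however singular. Splitting bundles were used to construct derived equivalences for symplectic resolutions in [12,13], and for the Langlands correspondence on smooth fibers in [14,4].

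Several questions remain open. We do not treat groups that are not simply-laced, the complement of the elliptic locus, nonzero discrete fluxes, or 't Hooft operators at branch points.

## 2. The Hitchin Fibration Over The Elliptic Locus

### 2.1 Review

Let $\mathfrak t$ be the Cartan subalgebra, $W$ the Weyl group, and ${}^LT$ the maximal torus of ${}^LG$. The character lattice of ${}^LT$ is the coroot lattice $\Lambda$ of $G$. The Hitchin base has dimension $d=(g-1)\dim G$, and each of its points $b$ determines a cameral cover $\pi:\tilde C_b\to C$. The point is *elliptic* if $\tilde C_b$ is reduced and its monodromy group $W_b\subset W$ fixes no nonzero vector of $\mathfrak t$.

The total space $\tilde C\to B\times C$ is smooth, and we write $\tilde C^\circ$ for its unramified part. We have $Y=[X/\Gamma]$, where $\Gamma=H^1(C,\mathcal Z)$. An open set is called *big* if its complement has codimension at least two.

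We use the following standard facts [15–17]. Ngô twists the Higgs field by a line bundle of larger degree, but his arguments for these facts apply to $K_C$.

**(a)** $X$ and $Y$ are smooth, connected, symplectic Deligne-Mumford stacks of dimension $2d$. The map $h:X\to B$ is proper, flat and Lagrangian, with connected reduced fibers. Thus $X$, $Y$ and the fibers have trivial dualizing sheaves.

**(b)** The positive generator $\Theta$ of $\mathrm{Pic}(\mathrm{Bun}_G)$ satisfies $\Theta^{2h^\vee}=\det R\Gamma(\mathrm{ad}\,E)^{-1}$, where $h^\vee$ is the dual Coxeter number. It defines a line bundle on $X$. Some power $\Theta^{n_0}$ descends to a relatively ample bundle on the coarse space.

**(c)** The everywhere regular Higgs bundles form a smooth commutative group scheme $P\subset X$, with the Kostant section as zero. It is dense in every fiber and is the smooth locus of $h$. It acts on $X$ with affine stabilizers, and $\mathrm{Lie}\,P=\Omega^1_B$ acts by Hamiltonian vector fields. We write $t_s$ for translation by $s$. Points of $P/\Gamma$ are torsors under $J=(\pi_*{}^LT)^W$.

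**(d)** The affine part of $P_b$, of dimension $\delta(b)$, is isogenous to a product of local groups $R_x$, $x\in C$. The group $R_x$ is finite unless some Higgs field on the formal disc at $x$, with invariants $b$, is non-regular at $x$.

**(e)** The automorphism groups of points of $Y_b$, and the dual of $\pi_0(P_b)$, are subgroups of $({}^LT)^{W_b}$. This group is trivial outside the endoscopic strata. Those strata come from Hitchin bases of smaller groups of the same rank, so they have codimension at least two.

The affine part of $P_b$ has a fixed point in $X_b$, where $dh$ has rank at most $d-\delta(b)$. Generic smoothness then gives Ngô's inequality
$$\dim\{b:\delta(b)=k\}\le d-k.\tag{2.1}$$

*Duality On Smooth Fibers*

A point $c\in\tilde C_b^\circ$ identifies the centralizer of the Higgs field near $\pi(c)$ with the maximal torus. So $\mu\in\Lambda$ defines a Hecke modification, which is translation by a point $a_\mu(c)\in P_b$. It also defines a line bundle $L_\mu$ on $\tilde C^\circ\times_BY$, the weight $\mu$ line of the universal bundle. We normalize $L_\mu$ to be trivial along the zero section.

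When $\tilde C_b$ is smooth, there is an isomorphism of abelian varieties [2,4]
$$X_b\cong\mathrm{Pic}^0(Y_b),\qquad a_\mu(c)\mapsto L_{\mu,c}.\tag{2.2}$$
For such $b$ and any $\mu\ne0$, differences of the points $a_\mu(c)$ generate $X_b$. This holds because the norm map $\mathrm{Jac}(\tilde C_b)\otimes\Lambda\to X_b$ is onto and the orbit $W\mu$ spans $\mathfrak t$.

### 2.2 The Fibers In Codimension One

General singular fibers of Lagrangian fibrations were classified in [18]. Only the simplest kind occurs here.

*Lemma 1.* There is a big open set $B_1\subset B$ over which $X$ and $Y$ are varieties and each fiber is either an abelian variety or *nodal*. Nodal means that $P_b$ is an extension of an abelian variety $A_b$ by $\mathbb G_m$, that $X_b$ has normal crossings, and that the normalization $\nu:\tilde X_b\to X_b$ is a $\mathbb P^1$-bundle $\varpi:\tilde X_b\to A_b$ whose two boundary sections are glued by a translation.

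By (e) and (2.1), we may assume that there are no automorphisms, that $P_b$ is connected, and that $\delta\le1$. We first show that the affine part is a torus outside codimension two.

Let $\mathfrak D\subset\mathfrak t/W$ be the discriminant. As all roots are conjugate, the non-regular locus of $\mathfrak g$ is the closure of $G\cdot\ker\alpha$ for a single root $\alpha$. So if $R_x$ is infinite, the 1-jet of $b$ at $x$ lies in the closure of the tangent bundle of the smooth part of $\mathfrak D$. This is an irreducible condition of codimension two. Among the 2-jets satisfying it, those which are not simple tangencies at a smooth point of $\mathfrak D$ have codimension at least three in the space of all 2-jets. At a simple tangency, the local problem has semisimple rank one and split centralizer, and $R_x^0=\mathbb G_m$.

The Hitchin base surjects onto 2-jets at $x$, unless $g=2$ and $x$ is a Weierstrass point. At those six points we can still vary $b(x)$ and the derivatives of all invariants of degree at least three. Since the rank is at least two, tangency to $\mathfrak D$ at one of them has codimension two. In either case, we can discard a set of $b$ of codimension two so that every $R_x^0$ is a torus.

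Now suppose the affine part is $\mathbb G_m$. The singular points of $X_b$ are its fixed points. At such a point $z$, let $O$ be the tangent space to the orbit. It has dimension $d-1$, and $T_zX_b=O^\perp$. The group $\mathbb G_m$ acts faithfully on $X_b$, so it acts on the symplectic plane $O^\perp/O$ with nonzero opposite weights. The Hessian of its Hamiltonian is therefore nondegenerate on that plane. Thus $X_b$ has two smooth branches at $z$, one attracting and one repelling, which cross normally.

The map $P_b\to A_b$ extends equivariantly to the smooth variety $\tilde X_b$, with fibers $\mathbb P^1$. The attracting and repelling branches lie along different boundary sections. The gluing is equivariant, so it is a translation. This proves the lemma.

### 2.3 The Poincaré Sheaf

On $P\times_BX$ we define the line bundle
$$\mathcal L(s,x)=\Theta(sx)\otimes\Theta(s)^{-1}\otimes\Theta(x)^{-1}.\tag{2.3}$$
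We write $\mathcal L_s$ for its restriction to $\{s\}\times X_b$. The stack $X\times_BX$ is a normal local complete intersection, and $P\times_BX$ is big in it. Let $\mathcal P$ be the reflexive extension of $\mathcal L$. It is symmetric in the two factors.

Over $B_1$ the fibers are integral, so $\mathrm{Pic}(X/B_1)$ is separated. The map $\rho:s\mapsto\mathcal L_s$ is a homomorphism generically, and hence over all of $B_1$. By reflexivity,
$$\mathcal P(sx,y)\cong\mathcal L(s,y)\otimes\mathcal P(x,y)\quad\text{on }P\times_BX\times_BX.\tag{2.4}$$
In particular, every $\mathcal L_s$ is numerically trivial and translation invariant.

We now compare this with (2.2). The modification $a_\mu(c)$ twists the root line $\alpha$ of $\mathrm{ad}\,E$ by $\alpha(\mu)$ times the point $\pi(c)$. Up to a constant line and an overall sign, it therefore changes $\det R\Gamma(\mathrm{ad}\,E)$ by the line of weight $\sum_\alpha\alpha(\mu)\alpha=2h^\vee\mu$. We fix the direction of the modification so that $\mathcal L_{a_\mu(c)}^{2h^\vee}$ is the pullback of $L_{\mu,c}^{2h^\vee}$.

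Homomorphisms between abelian varieties form a torsion-free group. So for general $b$, the bundle $\mathcal L$ is the pullback of the Poincaré bundle of (2.2), and $\ker\rho=\Gamma$. Hence $\rho$ factors through $P/\Gamma$ over $B_1$, and $\mathcal P$ descends to $X\times_BY$. This is the sheaf in the theorem. By separatedness over $B_1$ and extension across codimension two,
$$\mathcal L(a_\mu(c),y)\cong L_\mu(c,y)\quad\text{on }\tilde C^\circ\times_BY.\tag{2.5}$$
By (e), it follows that every character of the automorphism group of a point of $X_b$ occurs in the fiber of some $\mathcal L_s$.

*The Cohomology Of The Fibers*

The differential of $\rho$ is defined over all of $B$. If $g_{ij}$ are transition functions for $\Theta$, it sends $df$ to the class of the cocycle $\{f,g_{ij}\}/g_{ij}$. We need the following form of a theorem of Matsushita [19].

*Lemma 2.* The map $d\rho$ induces an isomorphism of algebras $\Omega^\bullet_B\cong R^\bullet h_*\mathcal O_X$.

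Kollár's theorems [20], applied to the coarse space, say that $Rh_*\mathcal O_X$ is the sum of its shifted cohomology sheaves and that these are torsion-free. This complex is self-dual. So $\mathcal Ext^j(R^ih_*\mathcal O,\mathcal O_B)$ is torsion-free, and hence vanishes for $j>0$. The direct images are therefore locally free and commute with base change, and it suffices to check the lemma on fibers over $B_1$.

The abelian case is standard. On a nodal fiber, the two boundary sections induce the same map $H^\bullet(\tilde X_b,\mathcal O)\to H^\bullet(\mathrm{Sing}\,X_b,\mathcal O)$. The normalization sequence then shows that $H^\bullet(X_b,\mathcal O)$ is an exterior algebra on $d$ generators.

Finally, $\ker\rho$ preserves an ample class, so it is affine. If it contained $\mathbb G_m$, then $\Theta|_{X_b}$ could be linearized, with a single weight along the connected singular locus. Its degree on the fibers of $\varpi$ would then be zero. So $\ker\rho$ is finite and $d\rho$ is bijective.

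## 3. From Flatness To Duality

We write $\mathcal P^\vee=\mathcal Hom(\mathcal P,\mathcal O)$, and $\mathcal P_y$ for the restriction of $\mathcal P$ to $X_b\times\{y\}$. By symmetry, flatness over one factor implies flatness over the other.

*Proposition 3.* Suppose that $\mathcal P$ and $\mathcal P^\vee$ are flat over $Y$ above a nonempty open subset of $B$. Above that subset, each defines an equivalence and each is maximal Cohen-Macaulay.

### 3.1 The Equivalence

We adapt Arinkin's dimension count [5,9] so that it uses only flatness. The argument is the same for $\mathcal P$ and $\mathcal P^\vee$.

As the canonical bundles are trivial, the left and right adjoints of $\Phi$ coincide. Call this functor $\Phi'$. The kernel of $\Phi'\Phi$ is $\mathcal K[2d]$, where $\mathcal K$ is a perfect complex on $Y\times Y$ with derived fibers $R\mathrm{Hom}_X(\mathcal P_{y'},\mathcal P_y)$. These fibers lie in degrees $0,\dots,2d$.

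The derived restriction of $\mathcal P_{y'}$ from $X$ to $X_b$ has cohomology sheaves that are sums of copies of $\mathcal P_{y'}$. In the resulting spectral sequence the lowest nonzero term survives. Thus
$$R\mathrm{Hom}_X(\mathcal P_{y'},\mathcal P_y)=0\iff R\mathrm{Hom}_{X_b}(\mathcal P_{y'},\mathcal P_y)=0.\tag{3.1}$$

*The Dimension Of The Support*

Fix $y\in Y_b$, and let $V_y\subset Y_b$ be the set of $y'$ with $(y,y')$ in the support of $\mathcal K$. We claim that $\dim V_y\le\delta(b)$.

Put $\ell_y=\mathcal P_y|_{P_b^0}$. For $y'\in V_y$, some finite-dimensional space $H=\mathrm{Ext}^i_{X_b}(\mathcal P_{y'},\mathcal P_y)$ is nonzero. Translating both sheaves and using (2.4) gives $H\otimes\mathcal O\cong H\otimes\ell_y\ell_{y'}^{-1}$ on $P_b^0$. So $\ell_y\ell_{y'}^{-1}$ is torsion. If $y'$ and $sy'$ both lie in $V_y$, with $s\in P_b^0$, it follows that $\mathcal L_s|_{P_b^0}$ is torsion.

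Take an equivariant resolution of the closure of $P_b^0$ in the coarse space. Only countably many classes in its $\mathrm{Pic}^0$ become torsion on $P_b^0$. So the elements $s$ in question lie in countably many cosets of the stabilizer of the pullback of $\Theta^{n_0}$. This line bundle is big, so the identity component of its stabilizer acts faithfully on a linear system and is affine. The fibers of $P_b^0\times V_y\to Y_b$ therefore have dimension at most $\delta(b)$. This proves the claim, and the same bound holds with $y$ and $y'$ exchanged.

By (2.1), the support of $\mathcal K$ has dimension at most $2d$, and so codimension at least $2d$. The acyclicity lemma now shows that $\mathcal K[2d]$ is a Cohen-Macaulay sheaf of pure dimension $2d$. Its projective dimension is exactly $2d$, so $\mathrm{Hom}(\mathcal P_{y'},\mathcal P_y)\ne0$ at every point of its support.

*The Support Is The Diagonal*

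Consider a component of the support, with image $B'\subset B$. Equality holds throughout the dimension count, so each projection of the component is dense in a component of $Y_{B'}$. Its general point therefore has $y$ and $y'$ regular.

If $s$ lifts $y-y'$, then $H^0(X_b,\mathcal L_s)\ne0$. On a connected reduced fiber, a numerically trivial line bundle with a nonzero section is trivial. The elements $s$ with $\mathcal L_s$ trivial form a closed subgroup, which is finite by Lemma 2. So the component has dimension at most $\dim B'+d$, and $B'$ is dense. By Mukai's theorem for abelian varieties [21], the component is the diagonal, and $\mathcal K[2d]$ is generically a line bundle on it.

Away from the orbifold points the diagonal is a smooth subvariety, so the Cohen-Macaulay sheaf $\mathcal K[2d]$ is a line bundle on it. The unit $\Delta_*\mathcal O_Y\to\mathcal K[2d]$ vanishes nowhere on this locus, because $\mathcal P_y\ne0$. Both sheaves are Cohen-Macaulay, and the orbifold locus has codimension at least two. So the unit is an isomorphism and $\Phi$ is fully faithful.

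We finish as in [22]. Since the adjoints agree, $D^b(X)$ is the direct sum of the image of $\Phi$ and the kernel of $\Phi'$. Every indecomposable vector bundle has a nonzero map to the skyscraper sheaf at one fixed general point. So all vector bundles lie in one summand, and they generate the category. Hence $\Phi$ is an equivalence.

### 3.2 The Cohen-Macaulay Property

Let $\mathcal N$ be the cone of $\mathcal P^\vee\to R\mathcal Hom(\mathcal P,\mathcal O)$ on $X\times_BY$. Its support $\Xi$ is the locus where $\mathcal P$ is not Cohen-Macaulay. Suppose that $\Xi$ is nonempty.

Take a component of $\Xi$ of codimension $e$, whose image in $Y$ has codimension $e_1$. At its generic point, flatness gives both $\mathcal P$ and $\mathcal P^\vee$ depth at least $e_1$. There we also have an inequality of Hartshorne and Ogus [23],
$$\mathrm{depth}\,\mathcal P+\mathrm{depth}\,\mathcal P^\vee\le e+1.$$
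Indeed, if $i=\mathrm{depth}\,\mathcal P$, then $2\le i<e$, and local duality gives $H_{\mathfrak m}^{e-i+1}(\mathcal P^\vee)\cong\mathrm{Ext}^{e-i}(\mathcal P,\mathcal O)\ne0$. Hence $e-e_1\ge e_1-1$. The image consists of non-regular points, so (2.1) gives $e_1\ge\delta+1$, with $\delta$ the generic value along the component. Thus $e-e_1\ge\delta$.

Choose $y$ general in a component of the image of $\Xi$. Then $\mathcal N_y$ is nonzero, and its support has dimension at most $d-\delta$. The support is invariant under $P_b^0$, whose orbits have dimension at least $d-\delta$. So it is a finite union of closed orbits.

Since $y$ is not regular, section 3.1 and (3.1) show that $\mathcal P_y\otimes\mathcal L_s$ and $(\mathcal P^\vee)_y\otimes\mathcal L_s$ have no cohomology for any $s\in P_b$. By Serre duality the same holds for $R\mathcal Hom(\mathcal P_y,\mathcal L_s)$. Therefore
$$R\Gamma(X_b,\mathcal N_y\otimes\mathcal L_s)=0\quad\text{for all }s\in P_b.\tag{3.2}$$

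We show that this is impossible. By the remark after (2.5), we can tensor $\mathcal N_y$ with some $\mathcal L_s$ so that its direct image on the coarse space is nonzero. On the coarse space each of the orbits is an abelian variety $A$ of dimension $d-\delta$. For $s\in P_b^0$ the bundles $\mathcal L_s$ descend, and they define a smooth surjection $P_b^0\to\mathrm{Pic}^0(A)$.

The cohomology sheaves of our complex are translation invariant. Filtering by powers of the ideal of $A$ gives homogeneous bundles on $A$, which are iterated extensions of degree zero line bundles. The transform of such a line bundle with kernel $\mathcal L$ is a nonzero sheaf on $P_b^0$, placed in degree $d-\delta$. Up to this shift, the transform is thus exact and faithful on such extensions. So it cannot annihilate our complex. This contradicts (3.2) and completes the proof of Proposition 3.

### 3.3 The Nodal Fibers

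*Lemma 4.* After shrinking $B_1$ to a smaller big open set, Proposition 3 applies over $B_1$. If $y$ is a singular point of a nodal fiber, then $\mathcal P_y=\nu_*M$, where $M$ is a translation invariant line bundle of degree $-1$ on the fibers of $\varpi$. The same holds for $\mathcal P^\vee$.

A reflexive sheaf satisfies Serre's condition $S_2$, so it is flat over the points of $Y$ of codimension at most two. The image in $Y$ of the non-flat locus is thus a closed invariant set of codimension at least three. Over $B_1$ the orbits have dimension at least $d-1$. So the image of this set in $B_1$ has codimension at least two, and we remove it.

Now $\mathcal P_y$ is a translation invariant Cohen-Macaulay sheaf of rank one. By the classification of torsion-free modules on a node, it is either a line bundle or of the form $\nu_*M$. The singular points of $Y_b$ form a single orbit. So in the first case we would get a morphism $Y_b\to\mathrm{Pic}(X_b)$. It would contract the complete rational curves, contradicting the finiteness of $\ker\rho$.

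Finally, $\nu^*\mathcal L_s$ runs through all of $\varpi^*\mathrm{Pic}^0(A_b)$, and $\mathcal P_y\otimes\mathcal L_s$ has no cohomology. So $R\varpi_*M=0$ by [21], which means that $M$ has degree $-1$.

## 4. Differential Operators In Characteristic $p$

It remains to prove flatness over all of $B$. We treat $\mathcal P$; the proof for $\mathcal P^\vee$ is identical.

### 4.1 Reduction Modulo $p$

Flatness is étale-local, so we may first make the polarization principal. Let $\mathrm{Bun}$ be $\mathrm{Bun}_G$ with $\mathcal Z$ removed from the automorphism groups. The group $\Gamma$ preserves the class of $\Theta$. Its commutator pairing is nondegenerate, because $\Gamma=\ker\rho$ on a general fiber. So $\Theta$ descends to the quotient by a maximal isotropic subgroup $\Gamma_1$, and becomes a principal polarization on the smooth fibers of $X/\Gamma_1$.

Formula (2.3) on this quotient defines a sheaf that pulls back to $\mathcal P$. Lemmas 1, 2 and 4 and Proposition 3 hold, with the same proofs, when $X$ and $Y$ are both replaced by $X/\Gamma_1$. In this section, $X$, $P$ and $\mathrm{Bun}$ denote the quotients by $\Gamma_1$.

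We spread everything out over a finitely generated subring $\mathsf R\subset\mathbb C$. After localizing $\mathsf R$, the reflexivity of $\mathcal P$, the identity (2.4), the three lemmas and the equivalence over $B_1$ hold at every geometric point of $\mathrm{Spec}\,\mathsf R$. Set
$$F_m=\mathrm{pr}_{1*}(\mathcal P\otimes\mathrm{pr}_2^*\Theta^m).$$
This sheaf is reflexive, because $\mathcal P$ is reflexive and $\mathrm{pr}_1$ is flat. Our goal is to show that in every sufficiently large characteristic $p$, the sheaf $F_p$ is locally free.

Take a geometric point of characteristic $p$, with field $k$. The Frobenius twist $X^{(1)}$ is again a fiber of our family, and we keep the same names for the objects on it. Fix $b_0\in B^{(1)}(k)$. Let $k'$ be an algebraic closure of $k(\hbar)$, and let $U$ be the strict henselization of $B^{(1)}_{k'}$ at $b_0$. We write $X_U$ for the pullback of $X^{(1)}$.

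*Lemma 5.* Let $U'\subset U$ be big. A line bundle on $X_{U'}$ that is numerically trivial on the generic fiber is the restriction of $\mathcal L_s$ for some $s\in P(U)$.

The principal polarization gives $s$ at the generic point. By properness, $s$ extends over the points of codimension one. It lands in the smooth locus $P$ because $X_U$ is regular. The fibers there are integral and $U$ is regular and local, so the two line bundles agree over a big open set. We may take this set to be $U'$. It remains to extend $s$ to $U$, and it suffices to extend the associated $J$-torsor.

That torsor is a $W$-equivariant ${}^LT$-bundle on $\tilde C_{U'}$ which is equivariantly trivial locally on $C\times U'$. Since $\tilde C_U$ is regular, the bundle and its equivariant structure extend. The obstruction to local triviality at a point $c$ lies in $H^1(W_c,{}^LT)$, where the stabilizer $W_c$ is a reflection group of order prime to $p$.

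The restriction of this class to a reflection is locally constant along the fixed divisor of that reflection. It vanishes over $U'$, so it vanishes everywhere. A representing cocycle therefore takes values $\alpha_i^\vee(z_i)$ on the simple reflections of $W_c$. It is then the coboundary of any $t\in{}^LT$ with $\alpha_i(t)=z_i$ for all $i$. This proves the lemma.

### 4.2 The Azumaya Algebra

On a smooth variety $N$ in characteristic $p$, the crystalline differential operators form an Azumaya algebra on $(T^*N)^{(1)}$ [24]. Restricting it to the graph of a one-form $\lambda$ gives a class $\kappa(\lambda)\in\mathrm{Br}(N^{(1)})$. The map $\kappa$ is additive and commutes with pullback. The algebra itself has class $\kappa(\theta)$, where $\theta$ is the Liouville form [14,25].

We write the relevant part of $\mathrm{Bun}$ as $[N/GL_n]$. Over $X$ the stabilizers are finite, of order prime to $p$, and quantum Hamiltonian reduction preserves the Azumaya property [13, §4]; see also [14,4]. We apply the reduction to the Rees algebra, with parameter $\hbar$. It commutes with setting $\hbar=0$, because the moment map is smooth and the Frobenius kernel of $GL_n$ acts freely.

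Let $K$ be the canonical bundle of $\mathrm{Bun}$. In characteristic $p$, the line bundle $K^{(p+1)/2}$ plays the role of $K^{1/2}$. Let $\mathcal A_0$ and $\mathcal A$ be the algebras of operators on $K^{(p+1)/2}$ and on $K^{(p+1)/2}\otimes\Theta$. Let $\mathcal M$ be the bimodule of operators from the first bundle to the second. All three are locally free of rank $p^{2d}$ on $X^{(1)}\times\mathbb A^1_\hbar$, and they have the following properties.

* At $\hbar=0$, both algebras are $\mathrm{Fr}_*\mathcal O_X$ with its Poisson bracket, and $\mathcal M$ is $\mathrm{Fr}_*\Theta$.
* For $\hbar\ne0$, both algebras are Azumaya, with class $\kappa(\hbar^{-p}\theta)$ at the generic point.
* The formal adjoint gives an anti-involution $\tau$ of $\mathcal A_0$ over $X^{(1)}$. It sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$. It descends through the reduction because $GL_n$ is unimodular. This is the time-reversal symmetry of section 11.1 of [1].

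*Lemma 6.* On $X_U$ we have $\mathcal A=\mathcal End\,S$, where $S$ has rank $p^d$ and $\det S\cong\Theta^{p^{d-1}}\otimes\mathcal L_s$ for some $s\in P(U)$.

We first split $\mathcal A_0$, by a calculation modeled on [14,4]. Fix $\mu\ne0$. The map
$$\sigma:(\tilde C^\circ)^d_B\to X,\qquad(c_1,\dots,c_d)\mapsto\textstyle\sum_i a_\mu(c_i),$$
is dominant and generically finite, of a degree independent of $p$.

The bundle underlying the Kostant section is constant. Near $\pi(c_i)$ it is modified by a transition function $\gamma=u(t-t_i)^\mu u^{-1}$, with $u$ regular, which commutes with the Higgs field $\varphi$. A first order variation is
$$\dot\gamma\gamma^{-1}=(1-\mathrm{Ad}\,\gamma)(\dot uu^{-1})-\frac{\dot t_i}{t-t_i}\,\mathrm{Ad}(u)\mu .$$
The first term pairs to zero with $\varphi$. Taking residues gives $\sigma^*\theta=\pm\sum_i\mathrm{pr}_i^*\lambda$, where $\lambda=\langle\mu,\varphi\rangle$ is the tautological one-form, regular on all of $\tilde C$.

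The class $\kappa(\hbar^{-p}\lambda)$ vanishes on $\tilde C_U$. Indeed, it splits on the closed fiber, which is a proper curve over an algebraically closed field, and splittings on a curve are unobstructed. So the class of $\mathcal A_0$ at the generic point of $X_U$ is killed by $\deg\sigma$. It is also killed by $p$, so it vanishes for $p>\deg\sigma$. Since $X_U$ is regular, $\mathcal A_0=\mathcal End\,S_0$ on all of $X_U$.

Next we compute $c_1(S_0)$ in the Néron-Severi group $NS$ of the geometric generic fiber. This abelian variety is defined over an algebraic closure of $k(B^{(1)})$. An automorphism over that field sending $\hbar$ to $-\hbar$ acts trivially on $NS$. Because of $\tau$, it carries $S_0$ to $S_0^\vee$ tensored with a line bundle. Thus $2c_1(S_0)\in p^dNS$, and so $c_1(S_0)=p^dn$ for a Galois invariant class $n$.

The classes $2n$ and $p^dn$ are represented by line bundles on the generic fiber itself, the first by a pullback of the Poincaré bundle. So $n$ is too. After twisting $S_0$, we may assume that $n=0$.

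Put $S=\mathcal M\otimes_{\mathcal A_0}S_0$. It splits $\mathcal A$, and $\mathcal M=S\otimes S_0^\vee$. The slope $c_1/\mathrm{rank}$ of $\mathcal M$ on the generic fiber can be computed at $\hbar=0$, where it is the slope $\Theta/p$ of $\mathrm{Fr}_*\Theta$. So $S$ has slope $\Theta/p$, and Lemma 5 gives the formula for $\det S$.

### 4.3 The Splitting Bundle In Codimension One

*Lemma 7.* Let $u$ be a geometric point of $U$ of codimension at most one. Then:

1. $S_u$ is simple, and $h^1(X_u,\mathcal End\,S_u)\le d$.
2. $t_{p\xi}^*S_u\cong S_u\otimes\mathcal L_\xi$ for all $\xi\in P_u$.
3. If $X_u$ is nodal, the restriction of $S_u$ to each fiber of $\varpi$ is a sum of copies of $\mathcal O$ and $\mathcal O(1)$.

For the first statement, represent $Rh_*\mathcal A$ near $(b_0,0)\in B^{(1)}\times\mathbb A^1$ by a minimal free complex. By Lemma 2, its restriction to $\hbar=0$ has free cohomology $\mathrm{Fr}_*\Omega^\bullet_B$. So the differential has the form $\hbar\partial$. The reduction $\beta$ of $\partial$ modulo $\hbar$ is the Bockstein map. It is a derivation of $\Omega_B^\bullet$ with $\beta^2=0$.

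A function $f$ on $B$ has a unique $\tau$-invariant lift $\tilde f\in\mathcal A_0/\hbar^2$. Choose local generators $e_i$ of $\mathcal M/\hbar^2$, with $e_j=e_ig_{ij}$. Define local lifts $f_i\in\mathcal A/\hbar^2$ by $f_ie_i=e_i\tilde f$. Then
$$f_j-f_i=\hbar\,\{g_{ij},f\}/g_{ij}.$$
So $\beta(f)=\pm df$ under the isomorphism of Lemma 2. Up to sign, $\beta$ is therefore the de Rham differential.

By Cartier's theorem, its $i$-th cohomology is locally free of rank $\binom di$ on $B^{(1)}$. By semicontinuity, the fibers of the complex with differential $\partial$ have $h^i\le\binom di$ in a neighborhood of $(b_0,0)$. The image of $U$ lies in this neighborhood, and $\hbar$ is invertible on $U$. This proves the first statement.

For the second, let $(x,\xi)\in P_u\times P_u$ act on simple bundles by $E\mapsto t_x^*E\otimes\mathcal L_\xi^{-1}$. The moduli space of simple bundles has dimension at most $d$ at $S_u$. So the stabilizer of $S_u$ has dimension at least $d$. Taking determinants, its points satisfy $\rho(p^{d-1}(x-p\xi))=0$. Now $P_u$ is semi-abelian and $\ker\rho$ is finite. So the solutions of this equation form finitely many cosets of the connected $d$-dimensional group $\{x=p\xi\}$. The stabilizer must contain that group.

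For the third statement, note that $u$ lies over the generic point of $\Delta\times\mathbb A^1$, where $\Delta$ is a component of the discriminant. Choose a fiber $\iota:\mathbb P^1\to X$ of $\varpi$ over the geometric generic point of $\Delta$. The map $\iota$ is unramified. The symplectic form identifies its conormal bundle with $(T\mathbb P^1)^\perp$, which has the filtration
$$T\mathbb P^1\subset T\tilde X_b\subset(T\mathbb P^1)^\perp,$$
with quotients $\mathcal O(2)$, $\mathcal O^{d-1}$ and $\mathcal O^{d-1}$.

The restriction of $\mathrm{Fr}_*\mathcal O_X$ to the Frobenius twist of this curve is the structure sheaf of a thickening of $\mathbb P^1$. Its graded pieces are quotients of symmetric powers of the conormal bundle, so it has no $H^1$. By semicontinuity in $\hbar$, we get $H^1(\mathbb P^1,\mathcal End\,S_u)=0$. The degrees of the summands of $S_u$ on this curve therefore differ by at most one.

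By Lemma 6, their average is $(\Theta\cdot\mathbb P^1)/p$, which lies strictly between $0$ and $1$ for large $p$. This proves the claim for one fiber of $\varpi$, and the second statement gives it for all fibers.

### 4.4 Proof Of Flatness

A bundle $E$ on an abelian variety is *semi-homogeneous* if each translate of $E$ is a twist of $E$ by a line bundle. We use two facts due to Mukai, valid in any characteristic [26]. The Chern character of such a bundle is numerically $\mathrm{rank}\cdot\exp(\text{slope})$. If $\chi(E)\ne0$, its cohomology lies in a single degree, which is zero when the slope is ample.

Over the preimage of $B_1$ in $U$, consider
$$Q=R\mathrm{pr}_{2*}(\mathcal P\otimes\mathrm{pr}_1^*S).$$
Its derived fiber at $y$ is $R\Gamma(X_u,S_u\otimes\mathcal P_y)$. We claim that this is one-dimensional for every $u$ as in Lemma 7 and every $y\in X_u$.

If $X_u$ is smooth, then $S_u$ is semi-homogeneous with Chern character $p^de^{\Theta/p}$. Since $\Theta$ is principal, the Euler characteristic is $1$, and the claim follows. On the generic fiber, $Q$ is a line bundle, and Riemann-Roch gives its class as $-p\Theta$.

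If $X_u$ is nodal, the Euler characteristic is still $1$. Suppose first that $y$ is singular, so that $\mathcal P_y=\nu_*M$. By Lemmas 4 and 7, $\nu^*S_u\otimes M$ is a sum of copies of $\mathcal O(-1)$ and $\mathcal O$ on each fiber of $\varpi$. Its derived direct image on $A_u$ is thus a vector bundle, which is semi-homogeneous by Lemma 7(2). The claim follows for this $y$. By semicontinuity it holds for some regular $y$, and by Lemma 7(2) it then holds for every regular $y$.

So $Q$ is a line bundle over a big open set $U'\subset U$. By Lemma 5, $Q^{-1}=\Theta^p\otimes\mathcal L_s$ with $s\in P(U)$. Over $B_1$ the transform is an equivalence, inverted by its adjoint. Grothendieck duality and (2.4) now give
$$S^\vee\cong\mathrm{pr}_{1*}(\mathcal P\otimes\mathrm{pr}_2^*Q^{-1})\cong t_s^*F_p\tag{4.1}$$
over $U'$. Both ends are reflexive, so they agree on all of $X_U$. Hence $F_p$ is locally free along the fiber over $b_0$, which was arbitrary.

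*Return To Characteristic Zero*

Suppose that $\mathcal P$ is not flat over the first factor. Then, for some complex point $x\in X_b$, the derived restriction $\mathcal T$ of $\mathcal P$ to $\{x\}\times X_b$ has $\mathcal H^{-1}(\mathcal T)\ne0$. Replacing $x$ by $sx$ tensors $\mathcal T$ with $\mathcal L_s$. By the remark after (2.5), we may therefore assume that $\mathcal H^{-1}(\mathcal T)\otimes\Theta$ has nonzero direct image on the coarse space.

We include $x$ and $\mathcal T$ in the data spread out over $\mathsf R$, and make the cohomology sheaves of $\mathcal T$ flat over $\mathsf R$. By Serre's theorem there is an $m_0$ such that, for all $m\ge m_0$ with $m\equiv1\pmod{n_0}$, two things hold at every geometric point of $\mathrm{Spec}\,\mathsf R$. The sheaves $\mathcal H^j(\mathcal T)\otimes\Theta^m$ have no higher cohomology, and $\mathcal H^{-1}(\mathcal T)\otimes\Theta^m$ has a nonzero section.

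For such $m$, the derived fiber at $x$ of $R\mathrm{pr}_{1*}(\mathcal P\otimes\mathrm{pr}_2^*\Theta^m)$ vanishes in positive degrees and is nonzero in degree $-1$. Near $x$ this complex is therefore the sheaf $F_m$, and $F_m$ is not locally free.

By Dirichlet's theorem we can take $m$ to be an arbitrarily large prime $p$, and then take a point of $\mathrm{Spec}\,\mathsf R$ of characteristic $p$. This contradicts (4.1). So $\mathcal P$ and $\mathcal P^\vee$ are flat, and Proposition 3 applies over all of $B$.

## 5. Zerobranes And Magnetic Eigenbranes

We return to the original $X$ and $Y$, and prove the last assertion of the theorem. Let $V=\bigoplus_\mu V_\mu$ be a representation of ${}^LG$, and let $c\in\tilde C^\circ$. The Wilson operator at $\pi(c)$ is the tensor product with the universal bundle in the representation $V$. With our normalization, this bundle is $\bigoplus_\mu V_\mu\otimes L_{\mu,c}$. Since the Higgs field is regular semisimple at $\pi(c)$, the 't Hooft operator has the abelianized form of [2],
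$$T_{V,c}=\bigoplus_\mu V_\mu\otimes t^*_{a_\mu(c)}.$$

Equations (2.4) and (2.5) give an isomorphism of kernels over all of $\tilde C^\circ$, and hence
$$t^*_{a_\mu(c)}\Phi(F)\cong\Phi(L_{\mu,c}\otimes F)$$
in families. Summing over $\mu$ completes the proof of the Duality Theorem.

Thus the dual of any zerobrane $y\in Y_b$ is a Cohen-Macaulay sheaf $\mathcal P_y$ of rank one on the whole fiber $X_b$. It is an eigenbrane of the operators $T_{V,c}$, and the eigenvalue is the fiber at $\pi(c)$ of the bundle $y$ in the representation $V$. For smooth $X_b$, this is the brane of section 5.5 of [1].

*Orbifold Points*

If $y$ has a nontrivial automorphism group, the zerobrane splits into fractional branes $\mathcal O_y\otimes\chi$, one for each character $\chi$ of that group. Correspondingly,
$$\mathcal P_y=\bigoplus_\chi\Phi(\mathcal O_y\otimes\chi).$$
Every summand is nonzero, because $\Phi$ is an equivalence. Every summand is maximal Cohen-Macaulay, and the ranks add up to one on each irreducible component of $X_b$. The fractional branes therefore partition the components of the Hitchin fiber into $|\mathrm{Aut}(y)|$ nonempty sets. This establishes, in complex structure $I$ and for all the groups considered here, the relation between fractional branes and reducible fibers proposed by Frenkel and Witten [27].
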